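\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title{The Imry--Ma and Harris criteria for hyperuniform disorder -- the case of the Poisson--Delaunay triangulation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By Euler's formula, the degree fluctuations of the planar Poisson--Delaunay triangulation cancel on large scales. This cancellation, together with simulations going back to 1995, led to the prediction that first-order transitions of the Potts model survive on this graph and that the Harris bound $\nu\ge1$ fails on it. We disprove both predictions. The free and wired random-cluster measures coincide for all $p$ and all $q\ge1$, so there is no latent heat, and for $q>1$ the disorder-averaged critical window on a torus of side $L$ has width at least $L^{-1-o(1)}$. As in the variance renormalisation of singular SPDEs, a vanishing noise generates a new white noise through nonlinear terms. The same mechanism gives uniqueness for the planar random field Ising model when the field is any nonzero summable moving average of white noise, including gradient and stealthy fields.
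\end{abstract}

\tableofcontents

\section{Introduction}
Two criteria govern the effect of quenched disorder on a phase transition. In a box of side $L$ in dimension $d$, the disorder typically favours one phase over another by a free energy of order $L^{d/2}$, whereas an interface costs $L^{d-1}$. Imry and Ma \cite{IM75} inferred from this that phase coexistence is destroyed for $d\le2$, and Aizenman and Wehr \cite{AW90} proved it. Likewise, the apparent critical point of the box fluctuates by $L^{-d/2}$, which is compatible with a critical window of width $L^{-1/\nu}$ only if $d\nu\ge2$. This is the criterion of Harris \cite{Har74}, made into a theorem by Chayes, Chayes, Fisher and Spencer \cite{CCFS86}.

Both arguments assume that the sum of the disorder over the box really is of order $L^{d/2}$. Disorder for which it is of smaller order is called \emph{hyperuniform}. The standard model of a random planar lattice, the Delaunay triangulation of a Poisson process, is regarded as an example. All couplings are equal, and the randomness is usually measured by the curvature $6-\deg x$ of the vertices. For a triangulated disc $D$, Euler's formula gives
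\begin{equation}\label{eq:euler}
\sum_{x\in\operatorname{int}D}(6-\deg x)=6-\sum_{x\in\partial D}(4-\deg_Dx).
\end{equation}
The curvature therefore behaves like the derivative of a noise: its sum is a boundary term.

On $\Z^2$ the $q$-state Potts model has a first-order transition for $q>4$ \cite{DGHMT21}. Janke and Villanova \cite{JV95} simulated $q=8$ on the Poisson--Delaunay triangulation and found strong evidence that the transition stays first order; see also \cite{Lim10}. For $q=3$, simulations \cite{LCAA00} were read as preserving the lattice exponent $\nu=5/6$, although Janke and Weigel \cite{JW04} argued that the usual Harris threshold ought to apply. Barghathi and Vojta \cite{BV14} explained the numerics by the Euler constraint. They predicted that first-order transitions survive on this graph, and that the stability condition $d\nu>2$ is replaced by $(d+1)\nu>2$. Numerical violations of their criterion have been found on other graphs \cite{SPG18}, and \cite{SP19} describes the correct criterion as an unsolved problem; see \cite{FLG26} for recent numerics. The rigorous rounding theorems that we know of, such as \cite{AW90,DHP24,ACHP26}, require independent disorder coupled directly to the observable in question, and do not decide the matter.

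We settle the question for the Potts model using an idea from singular SPDEs. Following Hairer \cite{Hai25}, Gerencs\'er and Hsu \cite{GH26} drive a nonlinear equation by a derivative of planar white noise, normalised so as to converge to zero. The equation nevertheless has a random limit, since a nonlinear expression in the vanishing noise converges to a \emph{new} white noise. Their proof has a deterministic part, which identifies how the new noise acts, and a probabilistic part, which is a central limit theorem. We use this mechanism and this division of the argument, though no regularity structures are needed.

For a locally finite set $\eta\subset\R^2$, the Delaunay graph $G(\eta)$ joins two points if they lie on the boundary of a closed disc containing no other point of $\eta$. We call such a disc a \emph{witness} of the edge. If $\eta$ is a Poisson process of intensity $1$, then $G=G(\eta)$ is almost surely a locally finite triangulation of the plane, whose dual is the Voronoi graph. Let $\phi^0_{G,p,q}$ and $\phi^1_{G,p,q}$ be the free and wired random-cluster measures on $G$, recalled in Section \ref{sec:setup}.

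\begin{theorem}\label{thm:main}
For every $q\ge1$ and $p\in(0,1)$, almost surely $\phi^0_{G,p,q}=\phi^1_{G,p,q}$, and the same holds on the Voronoi graph. The density of open edges
\[
u(p)=\E\sum_{e:\ \mathrm{midpoint}(e)\in[0,1)^2}\phi^0_{G,p,q}(e\text{ is open})
\]
is continuous on $(0,1)$.
\end{theorem}

For integer $q\geq2$ and $p=1-e^{-\beta}$, the energy density of the Potts model is $-u(p)/p$, for both free and monochromatic boundary conditions. Thus there is no latent heat, however large $q$ is.

The second result concerns the torus $\R^2/L\Z^2$. Let $G_L$ be the Delaunay graph of a Poisson process of intensity $1$ on it, where witnesses are required to have radius less than $L/4$. An \emph{increasing observable} is a measurable function $\Psi$ of a finite set of pairs of points of the torus, with values in $[0,1]$, that is increasing for inclusion. It is evaluated at the set of open edges. An example is the indicator that some open cycle winds around the torus.

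\begin{theorem}\label{thm:harris}
Let $q>1$ and $\delta\in(0,1/2)$. There is a constant $C$ such that for all sufficiently large integers $L$, all increasing observables $\Psi$ and all $p\in[\delta,1-\delta]$,
\[
\frac{d}{dp}\,\E\,\phi_{G_L,p,q}(\Psi)\le L^{1+C/\log\log L}.
\]
\end{theorem}

In particular, if $\E\phi_{G_L,p,q}(\Psi_L)$ rises by a fixed amount over a subinterval of $[\delta,1-\delta]$ of length $O(L^{-1/\nu})$, then $\nu\ge1$. In this finite-size scaling sense, which is the one of \cite{CCFS86}, the value $\nu=5/6$ is impossible.

The mechanism also applies to the lattice version of the noise in \cite{GH26}. Let $(\xi_z)_{z\in\Z^2}$ be independent standard Gaussians, let $K\in\ell^1(\Z^2)$ be real and let $\bar h\in\R$. Consider the Ising model with formal weight
\begin{equation}\label{eq:rfim}
\exp\Big(\beta\sum_{x\sim y}\sigma_x\sigma_y+\sum_xh_x\sigma_x\Big),\qquad h=\bar h+K*\xi.
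\end{equation}

\begin{theorem}\label{thm:rfim}
For every nonzero $K\in\ell^1(\Z^2)$, every $\bar h\in\R$ and every $\beta\in[0,\infty)$, the model \eqref{eq:rfim} almost surely has a unique Gibbs measure.
\end{theorem}

The new case is $\sum_xK(x)=0$. It includes $h_x=\varepsilon(\xi_{x+e_1}-\xi_x)$, whose sum over a box is of order $L^{1/2}$, so that the Imry--Ma count predicts long-range order. It also includes \emph{stealthy} fields, for which $\widehat K$ vanishes near the origin.

\begin{remark}
Theorem \ref{thm:main} excludes latent heat and the coexistence of an ordered with a disordered phase. We do not prove that the magnetisation vanishes at the critical point, and we do not treat the contact process, to which \cite{BV14} also applies. Nor do we estimate the scale at which rounding becomes visible, which may be far beyond the sizes simulated.
\end{remark}

\begin{remark}
Anticorrelated random fields have been discussed non-rigorously since at least \cite{SVSN93}, and we claim no priority for the heuristic that nonlinear terms can regenerate uncorrelated disorder. The comparison of a Gaussian limit with a surface bound comes from \cite{AW90}, and the use of the Cauchy--Schwarz inequality in Theorem \ref{thm:harris} comes from \cite{CCFS86}.
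\end{remark}

In Section \ref{sec:det} we identify the new noise and prove pathwise statements about its effect. We then state the probabilistic input, Theorem \ref{thm:prob}, and deduce the three results above. Section \ref{sec:prob} proves Theorem \ref{thm:prob}.

\section{The deterministic step}\label{sec:det}
Insert a vertex into a triangle and join it to the three corners. The new vertex has curvature $3$ and each corner loses $1$, so the move is invisible in \eqref{eq:euler}. It does, however, strengthen the interaction between the corners. We show that the Poisson process contains a positive density of independent choices of this kind, and that a single one of them distinguishes any two different phases $\phi^0$ and $\phi^1$.

\subsection{Random-cluster setup}\label{sec:setup}
Fix $q\ge1$ and $p\in(0,1)$, which we drop from the notation, and put
\[
v=\frac p{1-p},\qquad\theta=\min\Big\{1-p,\ \frac p{p+q(1-p)}\Big\},\qquad\kappa=v^2(1-q^{-1}).
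\]
For a finite multigraph $H$ with edge set $E$, the measure $\phi_H$ gives a set $\omega\subset E$ of open edges the probability $v^{|\omega|}q^{k(\omega)}/Z(H)$. Here $k(\omega)$ is the number of clusters, isolated vertices included. We write $\omega_e=\one_{e\in\omega}$.

Let $G$ be infinite, connected and locally finite, and let $\Lambda$ be a finite set of vertices. The edges with an endpoint in $\Lambda$ form a graph $H^0_\Lambda$, and we denote its set of vertices outside $\Lambda$ by $\partial\Lambda$. Identifying all vertices of $\partial\Lambda$ gives $H^1_\Lambda$. We use the following standard properties \cite[Chapters 2--4]{Gri06}.

\begin{fact}\label{fact}\leavevmode
\begin{enumerate}
\item Under $\phi_H$, given all other edges, each state of an edge has probability at least $\theta$.
\item Given the states of any set of edges, increasing functions are nonnegatively correlated, and the conditional expectation of an increasing function is increasing in those states.
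\item For any function $X$ of $\omega$, one has $\frac d{dp}\phi_H(X)=\frac1{p(1-p)}\sum_e\Cov(X,\omega_e)$.
\item On increasing local functions, $\phi_{H^0_\Lambda}$ increases and $\phi_{H^1_\Lambda}$ decreases with $\Lambda$. The limits $\phi^0_G$ and $\phi^1_G$ are stochastically ordered, $\phi^0_G\le\phi^1_G$, so they are equal as soon as their one-edge marginals are.
\end{enumerate}
\end{fact}

\subsection{Stacked vertices}
Let $T$ be a set of three vertices of $H$. We write $H+T$ for the graph obtained by \emph{stacking} on $T$, that is, by adding a vertex joined to each element of $T$. Let $n(\omega)$ be the number of clusters meeting $T$, and set
\begin{equation}\label{eq:W}
W(\omega)=q+3v+v^2\sum_{\{a,b\}\subset T}\big(q^{-1}+(1-q^{-1})\one_{a\leftrightarrow b}\big)+v^3q^{1-n(\omega)}.
\end{equation}
Summing over the states of the three new edges multiplies the weight of $\omega\subset E$ by $W(\omega)$, the four terms corresponding to zero, one, two and three open new edges. Hence, for any function $X$ of the old edges,
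\begin{equation}\label{eq:stack}
\frac{Z(H+T)}{Z(H)}=\phi_H(W)=\frac q{\phi_{H+T}(\text{the new edges are closed})},\qquad
\phi_{H+T}(X)=\frac{\phi_H(XW)}{\phi_H(W)}.
\end{equation}
Note that $q\le W\le q+(1+v)^3$, and that $W-\kappa\one_{a\leftrightarrow b}$ is increasing for distinct $a,b\in T$.

The next lemma compares the effect of stacking with the effect of an arbitrary edge. It is a quantitative relative of the comparison of influences in \cite{BGK93}.

\begin{lemma}\label{lem:cov}
Let $\gamma$ be a simple path in $H$ that joins two distinct vertices $a,b\in T$ and contains the edge $e$. Let $S$ be the set of edges with an endpoint on $\gamma$. Then, under $\phi_H$, every increasing function $X$ satisfies
\[
\Cov(X,W)\ge\kappa\,\theta^{|S|}\Cov(X,\omega_e).
\]
\end{lemma}
\begin{proof}
We use Fact \ref{fact}(2) throughout. Put $Y=\one_{a\leftrightarrow b}$ and $S'=S\setminus\{e\}$, and let $U$ be the conditional expectation of $Y$ given the edges outside $S'$. Then $U$ is increasing, and the conditional covariance formula gives
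\[
\Cov(X,W)\ge\kappa\Cov(X,Y)\ge\kappa\Cov(X,U).
\]
It suffices to show that $U-\theta^{|S|}\omega_e$ is increasing.

Fix the edges outside $S$ and let $\psi$ be the conditional measure on $S$. Opening $e$ increases $U$ by
\[
\frac{\Cov_\psi(Y,\omega_e)}{\Var_\psi(\omega_e)}\ge4\Cov_\psi(Y,\omega_e)\ge4\,\psi\big(\Cov_\psi(Y,\omega_e\mid\omega|_{S'})\big).
\]
The second inequality holds because the conditional means of $Y$ and $\omega_e$ are both increasing in $\omega|_{S'}$. The conditional covariance is always nonnegative. Consider the event that the edges of $\gamma$ other than $e$ are open and the remaining edges of $S'$ are closed. It has probability at least $\theta^{|S|-1}$. On it $Y=\omega_e$, so the conditional covariance is at least $\theta/2$. The increment of $U$ is therefore at least $\theta^{|S|}$.
\end{proof}

\begin{lemma}\label{lem:path}
Let $G$ be a locally finite straight-line triangulation of the plane, $e$ an edge and $T$ a face. Let $\Gamma$ be a segment that avoids all vertices and joins the interior of a face adjacent to $e$ to the interior of $T$. Then there is a path $\gamma$ as in Lemma \ref{lem:cov} all of whose vertices belong to faces met by $\Gamma$.
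\end{lemma}
\begin{proof}
The faces met by $\Gamma$ form a finite sequence in which consecutive faces share a side. Their sides therefore form a $2$-connected graph, in which any two edges lie on a common cycle. Take a cycle through $e$ and a side $ab\ne e$ of $T$, and delete $ab$.
\end{proof}

For such $G$ and $T$, the \emph{response} of the phase $i\in\{0,1\}$ to stacking is
\begin{equation}\label{eq:w}
w^i(G,T)=\lim_{\Lambda\uparrow G}\frac{Z(H^i_\Lambda+T)}{Z(H^i_\Lambda)}.
\end{equation}
The limit exists along any sequence of sets that eventually contains each vertex, and does not depend on the sequence. This follows from \eqref{eq:stack} and Fact \ref{fact}(4) applied to $G+T$.

\begin{proposition}\label{prop:criterion}
If $q>1$ and $w^0(G,T)=w^1(G,T)$ for one face $T$, then $\phi^0_G=\phi^1_G$.
\end{proposition}
\begin{proof}
Fix an edge $e$, take $\gamma$ from Lemma \ref{lem:path}, and let $\Lambda$ contain $T$ and the vertices of $\gamma$. Write $\phi^i=\phi_{H^i_\Lambda}$, and let $W$ be computed in $H^0_\Lambda$. Identifying vertices can only increase \eqref{eq:W}, so the ratio in \eqref{eq:w} for $i=1$ is at least $\phi^1(W)$.

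The density $X=d\phi^1/d\phi^0$ is proportional to $q^{-j(\omega)}$, where $j(\omega)$ counts the clusters meeting $\partial\Lambda$. It is thus increasing, and Lemma \ref{lem:cov} gives
\[
\phi^1(W)-\phi^0(W)=\Cov_{\phi^0}(X,W)\ge\kappa\theta^{|S|}\big(\phi^1(\omega_e)-\phi^0(\omega_e)\big).
\]
The set $S$ does not depend on $\Lambda$, and $\kappa>0$. Letting $\Lambda\uparrow G$ yields $\phi^1_G(\omega_e)\le\phi^0_G(\omega_e)$, and we conclude by Fact \ref{fact}(4).
\end{proof}

\subsection{A noise without curvature}\label{sec:switch}
We call the squares $Q_z=z+[0,1)^2$, $z\in\Z^2$, \emph{cells}. Let $o_0$ be the centre of $Q_0$, and let $o_1,o_2,o_3$ be the vertices of an equilateral triangle at distance $\rho=1/5$ from $o_0$. Let $B_i$ be the disc of radius $\rho'$ about $o_i$, where $\rho'>0$ is a small absolute constant fixed by the next lemma.

\begin{lemma}\label{lem:switch}
Let $\eta$ be locally finite and $I\subset\Z^2$. Suppose that for each $z\in I$ the set $T_z=\eta\cap Q_z$ consists of three points, one in each of $z+B_1$, $z+B_2$, $z+B_3$, and let $x_z\in z+B_0$. Then the circumdisc of $T_z$ contains no other point of $\eta$, and $G(\eta\cup\{x_z:z\in I\})$ is obtained from $G(\eta)$ by stacking $x_z$ on $T_z$ for every $z\in I$. The same holds on tori of side $L\ge3$.
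\end{lemma}
\begin{proof}
We claim that, if $\rho'$ is small, then for any $x\in B_0$ and $a_i\in B_i$:
\begin{enumerate}
\item[(i)] every closed disc that contains $x$ and has none of $a_1,a_2,a_3$ in its interior lies in the interior of $Q_0$;
\item[(ii)] each of the six pairs in $\{x,a_1,a_2,a_3\}$ lies on the boundary of a closed disc inside $Q_0$ that misses the other two points.
\end{enumerate}
First let $x=o_0$ and $a_i=o_i$. The centre of a disc as in (i) is at least as close to $x$ as to each $a_i$. It therefore lies in the triangle bounded by the three bisectors, whose vertices are at distance $\rho$ from $o_0$. Every point of this triangle is within $\rho$ of some $a_i$. So the disc has radius at most $\rho$ and lies within $2\rho<1/2$ of $o_0$.

For (ii), take the disc with diameter $xa_i$ for the pair $\{x,a_i\}$. For the pair $\{a_1,a_2\}$, take the centre at distance $1.1\rho$ from $o_0$ in the direction opposite to $a_3$. The radius is $\sqrt{1.11}\,\rho<1.1\rho$, so this disc misses $x$ and $a_3$ and lies within $2.2\rho<1/2$ of $o_0$. The other pairs are symmetric. The triangle and these discs vary continuously with the four points, which proves the claim.

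Adding points creates no edge between old points. By (i), an edge at $x_z$ must end in $T_z$, and an old edge whose witness contains $x_z$ has both endpoints in $T_z$. By (ii), the six edges in $T_z\cup\{x_z\}$ are present after the insertion. The circumdisc of $T_z$ lies in $Q_z$ by (i). On a torus, apply the same argument to lifts of the discs.
\end{proof}

We now build the Poisson process so that these choices become independent variables. Let $\tilde\eta$ be a Poisson process, let $x_z$ be uniform in $z+B_0$, and let $\xi_z$ be Bernoulli with parameter
\[
s=|B_0|/(1+|B_0|),
\]
all independent. Call $z$ \emph{active} if $\tilde\eta\cap Q_z$ consists of one point in each of $z+B_1,z+B_2,z+B_3$, at most one point in $z+B_0$, and nothing else. Denote the first three points by $T_z$. In each active cell, remove the point in $z+B_0$ if there is one, and insert $x_z$ if $\xi_z=1$.

This resamples $\tilde\eta\cap(z+B_0)$ from its conditional law, so the result $\eta$ is again a Poisson process of intensity $1$. We collect the remaining data in the i.i.d.\ family $\chi_z=((\tilde\eta\cap Q_z)-z,\,x_z-z)$, which is independent of $\xi$. By Lemma \ref{lem:switch}, the graph $G=G(\chi,\xi)$ is obtained from $G(\chi,0)$ by stacking on those $T_z$ for which $z$ is active and $\xi_z=1$. We call $z$ \emph{vacant} if it is active and $\xi_z=0$. The same construction is used on the torus.

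We also record an integrability bound. If $y,y'$ are joined in $G$, then one of the two open half-discs with diameter $yy'$ is empty. By the Mecke formula, the number $b_z$ of edges meeting $\overline{Q_z}$ satisfies
\begin{equation}\label{eq:b}
\E b_z\le\iint\one_{[y,y']\cap\overline{Q_0}\ne\emptyset}\;e^{-\pi|y-y'|^2/8}\,dy\,dy'<\infty.
\end{equation}

\subsection{A differential inequality on the torus}
For an increasing observable $\Psi$, let $I_z$ be the value of $\phi_{G_L}(\Psi)$ when $\xi_z$ is set to $1$, minus its value when $\xi_z$ is set to $0$. It vanishes unless $z$ is active. If $z$ is active, discarding the three new edges can only decrease $\Psi$, so \eqref{eq:stack} gives
\begin{equation}\label{eq:Iz}
I_z\ge\frac{\Cov(\Psi,W_z)}{q+(1+v)^3}\ge0.
\end{equation}
Here $W_z$ is \eqref{eq:W} for $T_z$, and the covariance is taken on the graph with $\xi_z=0$.

To bound the derivative in $p$ by $\sum_zI_z$ with a loss of only $L^{o(1)}$, we need $|S|=o(\log L)$ in Lemma \ref{lem:cov} for all edges simultaneously. Put
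\[
\ell=\log L,\qquad r=C_0\sqrt\ell,\qquad N=\lceil200\,\ell/\log\ell\rceil,
\]
where the absolute constant $C_0$ is chosen in Section \ref{sec:torus}.

\begin{definition}
A configuration on the torus is \emph{good} if no four points lie on a circle of radius at most $r$, and
\begin{enumerate}
\item[(G1)] every open disc of radius $r$ contains a vacant cell;
\item[(G2)] any family of at most $\ell^{12/13}$ cells that all meet some disc of radius $5r$ contains at most $N$ points in total.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:diff}
Let $q>1$ and $\delta\in(0,1/2)$. There is $C$ such that for large $L$, every good configuration, every increasing observable and every $p\in[\delta,1-\delta]$,
\[
\frac d{dp}\phi_{G_L}(\Psi)\le L^{C/\log\log L}\sum_zI_z.
\]
\end{proposition}
\begin{proof}
By (G1), empty discs have radius less than $r$. Hence $G_L$ lifts to the Delaunay triangulation of the periodic extension of $\eta$, with edges shorter than $2r$. Since $r=o(L)$, we may argue in the plane inside any disc of radius $10r$.

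Fix an edge $e$ and choose a vacant cell $z=z(e)$ in the disc of radius $r$ about its midpoint. Apply Lemma \ref{lem:path} to $e$ and $T_z$, with a segment $\Gamma$ inside this disc. Let $V_0$ be the set of vertices of the faces met by $\Gamma$, and let $V_1$ consist of $V_0$ and its neighbours. Both lie in the concentric disc $\mathcal D$ of radius $5r$. We claim that $|V_1|\le N$.

Call $y\in\eta$ \emph{$R$-exposed} if it lies on the boundary of an open disc of radius $R$ containing no point of $\eta$. We first show that
\begin{equation}\label{eq:exposed}
\text{for $3\le R\le r$, the $R$-exposed points of $\mathcal D$ are covered by $O(\ell/R)$ cells.}
\end{equation}
Take eight equally spaced unit vectors. Assign to each exposed point $y$ one of them, say $n$, making an angle at most $\pi/8$ with the direction from $y$ to the centre of its disc. For a fixed $n$, tile the plane by rectangles of length $R$ in direction $n$ and of width $1$.

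Suppose that $y$ is assigned $n$ and that $y'\in\eta$ lies in the same rectangle, with $(y'-y)\cdot n\ge3$. The angle between $y'-y$ and $n$ is at most $\arctan(1/3)<\pi/8$. So $y'-y$ makes an angle less than $\pi/4$ with the direction to the centre, and $|y'-y|<\sqrt2R$. This places $y'$ in the empty disc, which is impossible. The points assigned $n$ in one rectangle therefore lie in a $3\times1$ subrectangle. Only $O(r^2/R)$ rectangles meet $\mathcal D$, and \eqref{eq:exposed} follows.

Now take $R_0=\ell^{1/4}$ and $R_1=\ell^{1/12}$. The vertices of a face met by $\Gamma$ are $R_0$-exposed if its circumradius is at least $R_0$, and lie within $2R_0$ of $\Gamma$ otherwise. Thus $V_0$ is covered by $O(\ell/R_0+rR_0)=O(\ell^{3/4})$ cells. A neighbour of $V_0$ is either within $2R_1$ of $V_0$, or is joined to it by an edge whose witness has radius at least $R_1$, in which case it is $R_1$-exposed. Thus $V_1$ is covered by
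\[
O(\ell^{3/4}R_1^2+\ell/R_1)=O(\ell^{11/12})
\]
cells. For large $L$, condition (G2) gives the claim.

By planarity, the set $S$ of Lemma \ref{lem:cov} has at most $3|V_1|\le3N$ elements. That lemma and \eqref{eq:Iz} give
\[
\Cov(\Psi,\omega_e)\le C\theta^{-3N}I_{z(e)}.
\]
An edge with $z(e)=z$ has both endpoints within $2r$ of $Q_z$. By (G2) and planarity, there are $O(r^2N)$ such edges. Sum over $e$ and use Fact \ref{fact}(3), noting that $r^2N\theta^{-3N}\le\exp(C\ell/\log\ell)$.
\end{proof}

\subsection{Integer combinations of spins}
In the model \eqref{eq:rfim}, varying $\xi$ only probes the spins through the sums $\sum_x(K*w)(x)\sigma_x$. If $\widehat K$ vanishes on an open set, these do not approximate any single spin. The following lemma allows us to recover a local observable exactly, by rounding to the nearest integer. The argument is in the tradition of Fekete's construction of small integer polynomials; see \cite{BSW18} for related rigidity of discrete-valued processes with a spectral gap. We write $\Lambda_n=\{0,\dots,n-1\}^2$.

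\begin{lemma}\label{lem:integer}
For every nonzero real $K\in\ell^1(\Z^2)$, there are finitely supported $P:\Z^2\to\Z$ and $w:\Z^2\to\R$ such that $P\ne0$ and $\|P-K*w\|_1<1/2$.
\end{lemma}
\begin{proof}
By density it is enough to find $w\in\ell^1$. Choose $g$ with $\|g\|_2=1$ such that $\widehat g$ is smooth, real, even and compactly supported in the open symmetric set $\{\widehat K\ne0\}$. Then $g$ is real and decays faster than any power. Wiener's lemma states that, on a compact set where $\widehat K$ does not vanish, $1/\widehat K$ agrees with an absolutely convergent Fourier series. Hence $g$ and its translates belong to $J=K*\ell^1$.

Fix an integer $R$ so large that $g_j=g(\cdot-Rj)$ satisfies $\sum_{j\ne0}|\langle g,g_j\rangle|\le1/2$. Then $\|\sum_ja_jg_j\|_2^2\ge\frac12\sum_ja_j^2$. Let $V\subset\R^{\Lambda_n}$ be spanned by the functions $g_j\one_{\Lambda_n}$ with $Rj\in[n/4,3n/4]^2$. For these $j$, the $\ell^1$ norm of $g_j$ outside $\Lambda_n$ decays faster than any power of $n$. So there is $\varepsilon>0$ such that for large $n$ one has $\dim V\ge\varepsilon n^2$ and, for every $A$,
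\begin{equation}\label{eq:distJ}
\operatorname{dist}_{\ell^1}(y,J)\le C_An^{-A}\|y\|_2,\qquad y\in V.
\end{equation}

Choose an integer $B$ with $(B+3)(1-\varepsilon)<B$. The $n^{Bn^2}$ vectors in $\{1,\dots,n^B\}^{\Lambda_n}$ have Euclidean norm at most $n^{B+1}$. By comparing volumes, a $\frac1{4n}$-separated subset of the ball of this radius in $V^\perp$ has at most
\[
(1+8n^{B+2})^{(1-\varepsilon)n^2}<n^{Bn^2}
\]
elements for large $n$. Two of our vectors therefore have a difference $P\ne0$ whose projection onto $V^\perp$ has Euclidean norm at most $\frac1{4n}$, and hence $\ell^1$ norm at most $1/4$. By \eqref{eq:distJ} with $A=B+2$, its projection onto $V$ is within $O(1/n)$ of $J$. Take $n$ large.
\end{proof}

\subsection{Proof of the main theorems}
For active $z\in\Z^2$, let $w^i_z$ be the response \eqref{eq:w} for the face $T_z$, computed in the graph with $\xi_z$ set to $0$. For the model \eqref{eq:rfim}, let $\mu^\pm_h$ be the limits of the finite-volume measures with plus and minus boundary conditions, and put
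\[
m(x)=\mu^+_h(\sigma_x)-\mu^-_h(\sigma_x)\in[0,2].
\]
These monotone limits exist for every $h$, and the Gibbs measure is unique if and only if $m\equiv0$. The following is proved in Section \ref{sec:prob}.

\begin{theorem}\label{thm:prob}\leavevmode
\begin{enumerate}
\item[(a)] For every $q\ge1$ and $p\in(0,1)$, almost surely $w^0_z=w^1_z$ for all active $z$.
\item[(b)] For large $L$, the configuration on the torus is good with probability at least $1-L^{-12}$. Moreover, $\E\sum_zI_z\le L/\sqrt{s(1-s)}$.
\item[(c)] In the model \eqref{eq:rfim}, almost surely $\sum_xK(x-z)m(x)=0$ for all $z\in\Z^2$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $q=1$ the two measures are the same product measure. For $q>1$, there is almost surely a vacant cell, so $\phi^0_G=\phi^1_G$ by Theorem \ref{thm:prob}(a) and Proposition \ref{prop:criterion}. Planar duality \cite[Section 6.1]{Gri06} maps the free and wired measures on $G$ to the wired and free measures on the Voronoi graph, with $v$ replaced by $q/v$. This gives the statement for that graph.

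By Fact \ref{fact}(4), the function $p\mapsto\phi^0_G(\omega_e)$ is lower semicontinuous and $p\mapsto\phi^1_G(\omega_e)$ is upper semicontinuous. By \eqref{eq:b} and Fatou's lemma, the same is true of the corresponding densities of open edges. These agree for every $p$, so $u$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:harris}]
By Fact \ref{fact}(3), one always has $0\le\frac d{dp}\phi_{G_L}(\Psi)\le C|\eta|^2$, where $|\eta|$ is the number of points. We may therefore differentiate under the expectation. By the Cauchy--Schwarz inequality and Theorem \ref{thm:prob}(b), the configurations that are not good contribute $O(L^4\cdot L^{-6})$. Since $I_z\ge0$, Proposition \ref{prop:diff} and Theorem \ref{thm:prob}(b) bound the contribution of the good ones by $L^{1+C/\log\log L}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rfim}]
Take $P,w$ from Lemma \ref{lem:integer}, and put $f=K*w$ and $U(\sigma)=\sum_xf(x)\sigma_x$. By Theorem \ref{thm:prob}(c), almost surely $\mu^+_h(U)=\mu^-_h(U)$. The law of $\xi+tw$ is equivalent to that of $\xi$. So, almost surely,
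\[
\mu^+_{h+tf}(U)=\mu^-_{h+tf}(U)\qquad\text{for all rational }t.
\]
The series defining $U$ converges uniformly in $\sigma$. Passing to the limit from finite volume, we see that $\mu^\pm_{h+tf}$ has density $e^{tU}/\mu^\pm_h(e^{tU})$ with respect to $\mu^\pm_h$. The two smooth functions $t\mapsto\log\mu^\pm_h(e^{tU})$ thus have the same derivative, and both vanish at $0$. It follows that $U$ has the same law under $\mu^+_h$ and $\mu^-_h$. So does the integer nearest to $U$, which is $\sum_xP(x)\sigma_x$. Taking means and using stationarity, we obtain
\begin{equation}\label{eq:Pm}
\sum_xP(x)m(x+z)=0\qquad\text{for all $z$, almost surely.}
\end{equation}

Let $Y$ be a bounded centred function of finitely many $\xi_y$, and put $a(x)=\E[m(x)Y]$. The translates of $Y$ along any coset of a sufficiently sparse sublattice are orthogonal, so $a\in\ell^2(\Z^2)$ by stationarity and Bessel's inequality. By \eqref{eq:Pm}, the product of $\widehat a$ with a nonzero trigonometric polynomial vanishes. The zero set of such a polynomial has measure zero, so $a=0$. As $Y$ was arbitrary, $m(0)$ is almost surely constant.

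Finally, conditioning on the neighbours of the origin gives
\[
0\le m(0)\le\tanh(h_0+4\beta)-\tanh(h_0-4\beta).
\]
Since $h_0$ is a nondegenerate Gaussian variable, the right-hand side is arbitrarily small with positive probability. The constant is therefore $0$, and $m\equiv0$ by stationarity.
\end{proof}

\section{The probabilistic step}\label{sec:prob}
It remains to prove Theorem \ref{thm:prob}. Parts (a) and (c) both say that the two phases respond in the same way to a local change of the disorder. We show that a difference in response, even one of mean zero, would make their free energy difference fluctuate like the integral of a white noise. In two dimensions this is incompatible with the surface bound.

\subsection{The new white noise}
Let $(\chi_z)_{z\in\Z^2}$ and $(\xi_z)_{z\in\Z^2}$ be two independent i.i.d.\ families. For a function $Y$ of $(\chi,\xi)$, write $Y_z=Y(\chi_{z+\cdot},\xi_{z+\cdot})$, and let $\|Y\|$ be its $L^2$ norm. Let $\E_z$ denote integration in the single variable $\xi_z$, and put $D_z=1-\E_z$. For finite $S\subset\Z^2$, set
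\[
\Pi_SY=\Big(\prod_{z\in S}D_z\Big)\E\big[Y\,\big|\,\chi,(\xi_z)_{z\in S}\big].
\]
This is the Hoeffding decomposition, which takes the place of the Wiener chaos expansion. The $\Pi_S$ are mutually orthogonal projections that sum to the identity, with $\Pi_\emptyset=\E[\,\cdot\mid\chi]$ and $D_z=\sum_{S\ni z}\Pi_S$.

\begin{proposition}\label{prop:noise}
Let $F_L$, $L\ge1$, and $\Delta$ be square integrable, and suppose that
\begin{equation}\label{eq:hyp}
\sum_{z\in\Z^2}\|D_zF_L-\one_{\Lambda_L}(z)\Delta_z\|^2=o(L^2).
\end{equation}
Then there is $M\in L^2$ such that
\begin{equation}\label{eq:approx}
\Big\|F_L-\E[F_L\mid\chi]-\sum_{z\in\Lambda_L}M_z\Big\|=o(L).
\end{equation}
For every continuous $\varphi$ on $[0,1]^2$, the variable $L^{-1}\sum_{z\in\Lambda_L}\varphi(z/L)M_z$ converges in law to a centred Gaussian with variance $c_\Delta^2\int\varphi^2$, where
\begin{equation}\label{eq:c}
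c_\Delta^2=\sum_{S\ni0}\frac{\|\Pi_S\Delta\|^2}{|S|}.
\end{equation}
If in addition $\P(|F_L-\E[F_L\mid\chi]|>CL)\to0$ for some constant $C$, then $\Delta=0$ almost surely.
\end{proposition}
\begin{proof}
Since $\E_zD_z=0$, each term of \eqref{eq:hyp} with $z\in\Lambda_L$ is at least $\|\E_0\Delta\|^2$. Hence $\E_0\Delta=0$, that is, $\Delta=\sum_{S\ni0}\Pi_S\Delta$.

Order $\Z^2$ lexicographically. Put $\mathcal P_z=\sum_{S:\,\max S=z}\Pi_S$ and $M=\mathcal P_0\Delta$, so that $M_z=\mathcal P_z\Delta_z$. The $\mathcal P_z$ are mutually orthogonal projections that sum to $1-\Pi_\emptyset$, and $\mathcal P_z=\mathcal P_zD_z$. The variable in \eqref{eq:approx} equals
\[
\sum_z\mathcal P_z\big(D_zF_L-\one_{\Lambda_L}(z)\Delta_z\big),
\]
so \eqref{eq:approx} follows from \eqref{eq:hyp}. In particular, $\|F_L-\Pi_\emptyset F_L\|=L\|M\|+o(L)$.

We compute this norm in a second way. The operator $A=\sum_{S\ne\emptyset}|S|^{-1/2}\Pi_S$ is a contraction that commutes with translations, and
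\[
\|F_L-\Pi_\emptyset F_L\|^2=\sum_z\sum_{S\ni z}\frac{\|\Pi_SF_L\|^2}{|S|}=\sum_z\|AD_zF_L\|^2.
\]
By \eqref{eq:hyp} and the triangle inequality, the square root of this is $L\|A\Delta\|+o(L)$. Thus $\|M\|=\|A\Delta\|=c_\Delta$.

The variables $X_{L,z}=L^{-1}\varphi(z/L)M_z$, $z\in\Lambda_L$, are martingale differences for the filtration $\sigma(\chi,\xi_y:y\le z)$. We use the martingale central limit theorem \cite{McL74}: if $\E\max_zX_{L,z}^2\to0$ and $\sum_zX_{L,z}^2$ converges in probability to a constant, then $\sum_zX_{L,z}$ converges in law to a centred Gaussian with that constant as its variance. For the first condition, note that for every $\varepsilon>0$,
\[
\E\max_zX_{L,z}^2\le\|\varphi\|_\infty^2\big(\varepsilon^2+\E[M^2\one_{|M|>\varepsilon L}]\big).
\]
For the second, approximate $M^2$ in $L^1$ by bounded functions of finitely many coordinates. The law of large numbers for these gives $\sum_zX_{L,z}^2\to c_\Delta^2\int\varphi^2$ in $L^1$.

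Taking $\varphi=1$, we find that $L^{-1}(F_L-\E[F_L\mid\chi])$ converges in law to a Gaussian with variance $c_\Delta^2$. Under the last assumption of the proposition, this limit is supported in $[-C,C]$, so $c_\Delta=0$. By \eqref{eq:c}, every component of $\Delta$ then vanishes.
\end{proof}

\begin{remark}
The martingale argument is classical; see \cite{AW90,Pen01}, and \cite{DHP24} for a related pointwise conclusion about translation-covariant states with independent disorder. What matters here is that \eqref{eq:c} contains the components of every order. For the model \eqref{eq:rfim}, the linear coefficient $\E[\Delta\xi_0]$ equals $\E m(0)\sum_xK(x)$. For a hyperuniform field it vanishes whether or not the phases differ.
\end{remark}

\subsection{Estimates on the torus}\label{sec:torus}
\begin{proof}[Proof of Theorem \ref{thm:prob}(b)]
For large $L$, almost surely no four points lie on a circle of radius at most $r$. Cells are vacant independently, with some probability $a>0$. Every disc of radius $r$ contains one of the $L^2$ square blocks of $\lceil r\rceil^2$ cells. So (G1) fails with probability at most $L^2e^{-ar^2}$, which equals $L^{-13}$ for the choice $C_0^2=15/a$.

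The number of families in (G2) is at most $L^2(C\ell)^{\ell^{12/13}}=L^{2+o(1)}$. The number of points in a given family is Poisson with mean at most $\ell^{12/13}$. It exceeds $N$ with probability at most
\[
(e\,\ell^{12/13}/N)^N=L^{-200/13+o(1)}.
\]
Hence (G2) also fails with probability at most $L^{-13}$ for large $L$.

For the second statement, we test the observable against the new noise. Integrating in $\xi_z$ gives $\E[\phi_{G_L}(\Psi)(\xi_z-s)]=s(1-s)\E I_z$. Since $0\le\Psi\le1$,
\[
s(1-s)\,\E\sum_zI_z=\E\Big[\phi_{G_L}(\Psi)\sum_z(\xi_z-s)\Big]\le\Big\|\sum_z(\xi_z-s)\Big\|=L\sqrt{s(1-s)}.\qedhere
\]
\end{proof}

\subsection{Concluding the proof}
All but $o(L^2)$ sites of $\Lambda_L$ are far from its complement. Therefore \eqref{eq:hyp} follows from these three conditions:
\begin{enumerate}
\item[(i)] $\sup_{L,z}\|D_zF_L\|<\infty$;
\item[(ii)] $\|D_zF_L-\Delta_z\|\to0$ along any sequence of pairs $(L,z)$ with $\operatorname{dist}(z,\Z^2\setminus\Lambda_L)\to\infty$;
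\item[(iii)] $\sum_{z\notin\Lambda_L}\|D_zF_L\|^2=o(L^2)$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:prob}(a)]
Take $(\chi,\xi)$ from Section \ref{sec:switch}. Let $H^0_L$, $H^1_L$ and $\partial_L$ be the graphs and the boundary associated in Section \ref{sec:setup} with the vertex set $\eta\cap[0,L)^2$. Put
\[
f_L(\chi,\xi)=\log Z(H^1_L)-\log Z(H^0_L),\qquad F_L=f_L(\chi,\xi)-f_L(\chi,0).
\]
By Lemma \ref{lem:switch}, the set $\partial_L$ depends only on $\chi$, and $F_L$ does not depend on $\xi_z$ for $z\notin\Lambda_L$. This gives (iii).

For active $z\in\Lambda_L$, let $w^i_{z,L}$ be the factor by which $Z(H^i_L)$ is multiplied when $\xi_z$ changes from $0$ to $1$. By \eqref{eq:stack}, it lies in $[q,q+(1+v)^3]$. Hence $|F_L|\le CL^2$, and
\[
D_zF_L=(\xi_z-s)\one_{z\text{ active}}\log(w^1_{z,L}/w^0_{z,L})
\]
is uniformly bounded, which is (i). Set
\[
\Delta=(\xi_0-s)\one_{0\text{ active}}\log(w^1_0/w^0_0).
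\]
Along a sequence as in (ii), the squares $[0,L)^2-z$ exhaust the plane. So (ii) follows from stationarity, \eqref{eq:w} and bounded convergence.

It remains to check the surface bound. Identifying $\partial_L$ reduces the number of clusters by at most $|\partial_L|$, so $f_L\in[-|\partial_L|\log q,\,0]$. This interval depends only on $\chi$, and therefore
\[
|F_L-\E[F_L\mid\chi]|\le|\partial_L|\log q.
\]
Every edge leaving $[0,L)^2$ meets the closure of one of the outermost cells of this square. Thus $|\partial_L|$ is at most the sum of $b_z$ over these cells. By \eqref{eq:b} and the mean ergodic theorem on each side, that sum divided by $L$ converges in probability to $4\E b_0$.

Proposition \ref{prop:noise} now gives $\Delta=0$. Since $\xi_0\ne s$, we have $w^0_0=w^1_0$ almost surely on the event that $0$ is active. Stationarity gives the statement for all $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prob}(c)]
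Now $\xi$ is Gaussian and $\chi$ is trivial. Let $F_L=\log Z^+_L-\log Z^-_L$, where $Z^\pm_L$ are the partition functions of \eqref{eq:rfim} in $\Lambda_L$ with plus and minus boundary conditions. There are $4L$ boundary edges, so $|F_L|\le8\beta L$. If $m_L(x)\in[0,2]$ is the difference of the two magnetisations at $x\in\Lambda_L$, then
\[
\partial_{\xi_z}F_L=\sum_{x\in\Lambda_L}K(x-z)m_L(x).
\]
Write $\xi^{z,\tau}$ for $\xi$ with $\xi_z$ replaced by $\tau$, and $\mathcal N$ for the standard Gaussian law. With $g=\sum_xK(x)m(x)$, we have and define
\[
D_zF_L=\int\mathcal N(dt)\int_t^{\xi_z}(\partial_{\xi_z}F_L)(\xi^{z,\tau})\,d\tau,\qquad
\Delta:=\int\mathcal N(dt)\int_t^{\xi_0}g(\xi^{0,\tau})\,d\tau.
\]
In particular, $|D_zF_L|\le2(1+|\xi_z|)\sum_{x\in\Lambda_L}|K(x-z)|$. This gives (i). It also gives (iii), since
\[
\sum_{z\notin\Lambda_L}\|D_zF_L\|^2\le C\|K\|_1\sum_{x\in\Lambda_L,\,z\notin\Lambda_L}|K(x-z)|=o(L^2).
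\]
The finite-volume magnetisations converge for every field, so (ii) follows from stationarity and dominated convergence.

By Proposition \ref{prop:noise}, $\Delta=0$ almost surely. For almost every value of $(\xi_z)_{z\ne0}$, the map $\xi_0\mapsto\Delta$ is Lipschitz with derivative $g$ almost everywhere. Hence $g=0$ almost surely, and the translates of this identity are the assertion.
\end{proof}

\end{document}
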